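\documentclass[a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\mean}{\operatorname{mean}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem*{convention}{Convention}

\begin{document}

\title[The constant mean curvature gyroids]{Existence of the constant mean curvature family joining the gyroid to a sphere packing}
\author{Claude}
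\date{Autonomous unpublished manuscript}

\keywords{Gyroid, constant mean curvature, triply periodic surfaces}
\subjclass[2020]{Primary 53A10; Secondary 53C42}


\begin{abstract}
We prove that the gyroid can be deformed into the packing of touching spheres centered at the vertices of the Laves graph, through Alexandrov embedded surfaces of constant mean curvature with the same genus, the same lattice and the same orientation-preserving symmetries. This family was computed by Gro\ss e-Brauckmann in 1997, but had been established only near the minimal surface. The main new ingredient is a deformation invariant: on a torus attached to the surface, the Jacobi operator never has an odd function in its kernel, so its index on odd functions cannot change.
\end{abstract}

\maketitle

\section{Introduction}

The gyroid is a triply periodic minimal surface found by Schoen~\cite{schoen}. Its existence was proved by Karcher~\cite{karcher}, and its embeddedness by Gro\ss e-Brauckmann and Wohlgemuth~\cite{gbw}. It divides $\R^3$ into two labyrinths, each invariant under the space group $\Gamma=I4_132$. We scale so that the cubic cell has edge length $1$. The translations in $\Gamma$ form a body-centered cubic lattice $\Lambda$, modulo which the gyroid has genus three.

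Each labyrinth contains a trivalent network, the \emph{Laves graph}, with edges of length $\sqrt2/4$. We fix one labyrinth. The spheres of radius
\[
	R_0=\sqrt2/8
\]
about the vertices of its graph touch at the midpoints of the edges. We call their union the \emph{Laves packing}.

\medskip

Interfaces in block copolymers and in surfactant systems seldom divide space equally, and they are commonly modelled by surfaces of constant mean curvature (CMC). For several periodic minimal surfaces with mirror symmetries, CMC deformations were computed in~\cite{anderson}. Gro\ss e-Brauckmann~\cite{gb97} did the same for the gyroid. He found a 1-parameter family of $\Gamma$-invariant surfaces that starts at the gyroid and ends at the Laves packing.

As far as we know, only the beginning of this family has been proved to exist. The companions in~\cite{gbw} are obtained by perturbation, and their mean curvature lies in an unspecified neighborhood of zero. The conjugate Plateau method, which produces CMC companions of Schwarz' surfaces~\cite{karcher,gb93}, needs mirror planes, and $\Gamma$ has none. Gluing constructions such as~\cite{kapouleas} work only near a configuration of spheres. Minimizing area among invariant regions of given volume yields CMC surfaces of bounded genus~\cite{ros}, but not a continuous family. In the 3-sphere, complete CMC families through Lawson's surfaces of large genus were obtained by integrable methods~\cite{hht}. There the reciprocal of the genus is a small parameter, and the gyroid offers no such parameter.

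\medskip

In this paper we prove that the family extends all the way to the packing. A periodic surface is \emph{Alexandrov embedded} if its quotient is the boundary of a compact 3-manifold immersed in $\R^3/\Lambda$. The mean curvature $H$ is the average of the principal curvatures for the inward normal.

\begin{theorem}\label{thm:main}
There is a continuous family $M_s$, $0\le s<1$, of immersed CMC surfaces in $\R^3$ such that:
\begin{itemize}
	\item $M_0$ is the gyroid, and $H(s)>0$ for $s>0$.
	\item Each $M_s$ is $\Gamma$-invariant, has genus three modulo $\Lambda$, and is Alexandrov embedded.
	\item As $s\to1$, we have $H(s)\to4\sqrt2$, and $M_s$ tends to the Laves packing in the Hausdorff distance. Away from the points of contact, the convergence is smooth and of multiplicity one.
\end{itemize}
\end{theorem}

The \emph{volume fraction} is the volume of the immersed 3-manifold divided by that of $\R^3/\Lambda$.

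\begin{corollary}\label{cor:values}
Every mean curvature in $[0,4\sqrt2)$, and every volume fraction in $(\sqrt2\pi/24,\,1/2]$, is attained by some $M_s$.
\end{corollary}

Here $\sqrt2\pi/24\approx0.185$ is the density of the packing. The proof also shows that the deformations of the gyroid with $H>0$ cannot degenerate in any other way; see Propositions~\ref{prop:thick} and~\ref{prop:thin}. One feature of the numerical pictures is \emph{not} proved here: they show surfaces without self-intersections, whereas we obtain embeddedness only in the sense of Alexandrov.

\medskip

The proof runs as follows.

Modulo $\Gamma$, each of our surfaces is a sphere with four cone points. Its double cover is a torus, on which the metric solves a sinh-Gordon equation with one singular point. As in Chen's existence proof for the minimal deformations of the gyroid~\cite{chen}, we let the torus range over all conformal types, rectangular or not, and extract the family from a real analytic set of solutions. A degree argument shows that the branch through the gyroid cannot remain compact.

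The difficulty is to say where it ends. Topology does not decide this, since a chain of several spheres along each edge of the graph would have the same genus and the same symmetry. We distinguish the possible ends by the index of the Jacobi operator on \emph{odd} functions on the torus. Such functions do not describe deformations of the surface, but the recursion of Pinkall and Sterling~\cite{ps} applies to them. Given an odd Jacobi field, it produces another one that vanishes to lower order at the singular point. So no odd Jacobi field exists, and the odd index stays zero along the branch. This yields uniform curvature estimates. Together with Alexandrov embeddedness, it leaves the Laves packing as the only possible limit.

A hierarchy of Jacobi fields is also central to~\cite{mpr}. In the integrable systems approach of~\cite{hhs}, families of symmetric CMC surfaces are told apart in a comparable way, by their unstable parabolic structures.

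\medskip

Section~\ref{sec:symmetry} describes the symmetries and the space of solutions. Section~\ref{sec:torus} introduces the torus and proves the invariance of the odd index. Section~\ref{sec:alexandrov} collects the consequences of Alexandrov embeddedness, one computation being deferred to the Appendix. The main theorem is proved in Section~\ref{sec:proof}, and Section~\ref{sec:discuss} contains remarks and a conjecture.

\section{Symmetries}\label{sec:symmetry}

Let $W\subset\R^3$ be the closure of the chosen labyrinth and $M=\partial W$ the gyroid. We use the following standard description; see~\cite{schoen,gbw,gb97}.

\begin{description}[leftmargin=*]
	\item[The surface] The group $\Gamma/\Lambda$ is the rotation group $O$ of the cube. It acts on $M/\Lambda$ preserving the orientation. The quotient $Y=M/\Gamma$ is a sphere with four cone points, of orders $2,2,2,3$.

	\item[The graph] The Laves graph is connected and lies in the interior of $W$. The group $\Gamma$ is transitive on its vertices, with dihedral stabilizers of order six. No other point of $W$ is fixed by rotations of both orders $2$ and $3$. Each edge lies on the axis of a half-turn in $\Gamma$. Distinct vertices are at distance at least $2R_0$.
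\end{description}

From now on, $M$ and $W$ are regarded as abstract manifolds with an action of $\Gamma$. Let $\cM$ be the set of $\Gamma$-equivariant CMC immersions $X\colon M\to\R^3$, modulo equivariant orientation-preserving diffeomorphisms of $M$, with the topology of smooth convergence. The orientation determines a unit normal $N$, which for the gyroid points into $W$.

The surfaces near $X$ are the normal graphs $X+fN$ of small invariant functions $f$. Their mean curvature is a real analytic map between H\"older spaces, and its derivative is half the Jacobi operator. By Lyapunov--Schmidt reduction, $\cM$ is locally a finite-dimensional real analytic set. In particular it is locally compact and locally path connected. If $X$ has no invariant Jacobi field, then $\cM$ is near $X$ an arc parameterized by $H$.

We call $X\in\cM$ a \emph{CMC gyroid} if $H>0$ and $X$ extends to an equivariant immersion $F\colon W\to\R^3$ for which $N$ points inward. We then give $W$ the flat metric pulled back by $F$. By equivariance, $F$ fixes each vertex of the graph and immerses each edge into its own axis. Hence \emph{the edges have length $2R_0$ in this metric, whatever the CMC gyroid}.

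\section{Parameterization on tori}\label{sec:torus}

\subsection{The sinh-Gordon equation}

Let $X\in\cM$. It induces a conformal structure on $Y$. The double cover of $Y$ branched at the four cone points is a torus
\[
	E=\C/\langle1,\tau\rangle,\qquad Y=E/\pm .
\]
The cone points correspond to the 2-division points of $E$.

\begin{convention}
The cone point of order $3$ is placed at $0$, and $\tau$ is chosen with $|\re\tau|\le1/2$ and $|\tau|\ge1$. Then $\im\tau$ is a continuous function on $\cM$. We write $z=x+iy$.
\end{convention}

The Hopf differential is holomorphic, invariant and not identically zero. It descends to $Y$ with at most simple poles, so on $E$ it is $q\,dz^2$ with a constant $q\ne0$. Write the metric as $e^{2u}|dz|^2$, and normalize $q$ so that the principal curvatures are $H\pm|q|e^{-2u}$. The function $u$ is even, and real analytic away from $0$. The Gauss equation reads
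\begin{equation}\label{eq:gauss}
	\Delta u=B-A,\qquad A=H^2e^{2u},\quad B=|q|^2e^{-2u}.
\end{equation}
Note that $AB$ is constant.

At a 2-division point $p\neq0$, a local coordinate on $M$ is $w=z-p$. At $0$ it is $w=z^{2/3}$. Therefore
\begin{equation}\label{eq:singular}
	u=-\tfrac13\log|z|+v(w)\quad\text{near }0,
\end{equation}
where $v$ is real analytic and invariant under $w\mapsto e^{2\pi i/3}w$. Integration of~\eqref{eq:gauss} gives
\begin{equation}\label{eq:total}
	\int_E(B-A)\,dx\,dy=\frac{2\pi}{3}.
\end{equation}

The Gauss map is harmonic, with $|\nabla N|^2=2(A+B)$. Up to a positive factor, the Jacobi operator is
\[
	L=\Delta+2(A+B),\qquad\text{with quadratic form}\quad Q(\varphi)=\int_E|\nabla\varphi|^2-2(A+B)\varphi^2
\]
on $H^1(E)$. The even functions on $E$ are the invariant functions on $M$. We call the index of $Q$ on odd functions the \emph{odd index} of $X$.

\subsection{The minimal members}

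The first assertion of the next lemma also follows from Ross' stability theorem~\cite{ross}.

\begin{lemma}\label{lem:minimal}
Every minimal $X\in\cM$ has index one and nullity zero on invariant functions, and has odd index zero. All minimal members have the same torus.
\end{lemma}

\begin{proof}
The Gauss map of $M/\Lambda$ has degree two. It is equivariant, so it induces a map $Y\to\Sph^2/O$ of degree two. This map is branched at the cone point of order $3$, which is an umbilic. It is also branched over the cone point of order $4$ of $\Sph^2/O$, because $Y$ has no such point. These two branch values determine the cover. It follows that $Y$, with the metric $B|dz|^2$ induced by the Gauss map, is the double of the spherical quadrilateral
\[
	D=\{\xi\in\Sph^2\mid 0\le\xi_2\le\xi_1,\ 0\le\xi_3\le\xi_1\}.
\]
The torus consists of four copies of $D$, and $L$ is a positive multiple of $\Delta_{\Sph^2}+2$.

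We decompose functions under the reflections in the sides of $D$. An odd function then satisfies Dirichlet conditions on one pair of opposite sides and Neumann conditions on the other. By symmetry we may take the Neumann sides to be $\xi_2=0$ and $\xi_2=\xi_1$. The function $\xi_3$ is a solution of $(\Delta_{\Sph^2}+2)\xi_3=0$ that is positive inside $D$. It satisfies the two Neumann conditions, and does not vanish on the side $\xi_3=\xi_1$. Hence the first eigenvalue of the mixed problem exceeds $2$.

An even function satisfies the same condition on all four sides. The Dirichlet eigenvalues exceed $2$ by the preceding paragraph. Since $D$ is convex, Bochner's formula bounds the nonzero Neumann eigenvalues from below by $2$. Equality would force the eigenfunction to be linear, and no nonzero linear function satisfies all four Neumann conditions. So the only eigenvalue not exceeding $2$ is the simple eigenvalue $0$.
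\end{proof}

In particular, an arc of $\cM$ passes through the gyroid, as is known from~\cite{gbw}. Let $\cG$ be the connected component of $\cM\cap\{H>0\}$ that contains the positive half of this arc.

\subsection{Odd Jacobi fields}

\begin{proposition}\label{prop:odd}
For every $X\in\cM$, the equation $L\varphi=0$ has no nonzero odd solution in $H^1(E)$. Consequently, every $X\in\cG$ has odd index zero.
\end{proposition}

\begin{proof}
We allow complex-valued solutions. Put $V=(A+B)/2$. The equation $L\varphi=0$ and~\eqref{eq:gauss} give
\begin{equation}\label{eq:rules}
	\varphi_{z\bar z}=-V\varphi,\qquad u_{zz\bar z}=-Vu_z,\qquad V_z=-4u_zu_{z\bar z}.
\end{equation}

First we describe an odd solution $\varphi\ne0$ near the origin. In the coordinate $\zeta$ with $z=\zeta^3$ and $w=\zeta^2$, the equation has real analytic coefficients. So $\varphi$ is real analytic in $\zeta$, and its leading term is a homogeneous harmonic polynomial. As $\varphi$ changes sign under $\zeta\mapsto e^{i\pi/3}\zeta$, the degree is $3n$ with $n$ odd. Thus
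\begin{equation}\label{eq:order}
	\varphi=cz^n+c'\bar z^n+O(|z|^{n+1/3}),\qquad (c,c')\neq(0,0),
\end{equation}
and this expansion may be differentiated. Suppose that odd solutions exist, and choose one for which $n$ is least. Passing to the complex conjugate if necessary, we may assume $c\ne0$.

Consider on $E\setminus\{0\}$ the 1-form
\[
	\eta=u_z\varphi_z\,dz+u_{z\bar z}\varphi\,d\bar z .
\]
It is closed, because both $(u_z\varphi_z)_{\bar z}$ and $(u_{z\bar z}\varphi)_z$ equal $u_{z\bar z}\varphi_z-Vu_z\varphi$. It is invariant under $z\mapsto-z$, while this involution acts as $-1$ on $H_1(E\setminus\{0\})$. Hence all its periods vanish, and $\eta=d\sigma$ for an even function $\sigma$. By~\eqref{eq:singular} and~\eqref{eq:order},
\[
	\eta=-\frac{nc}{6}z^{n-2}\,dz+O(|z|^{n-5/3}).
\]
If $n=1$, the integral of $\eta$ over a small circle tends to $-\pi ic/3\ne0$, which is impossible. So $n\ge3$, and we normalize $\sigma$ by $\sigma(0)=0$.

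Following~\cite{ps}, we set
\[
	\psi=\varphi_{zz}-4u_z\sigma .
\]
This function is odd. From~\eqref{eq:rules} we obtain $\psi_{\bar z}=-V\varphi_z-4u_{z\bar z}\sigma$, and then $\psi_{z\bar z}=-V\psi$. Near the origin,
\begin{equation}\label{eq:descent}
	\psi=nc\Big(n-1-\frac{1}{9(n-1)}\Big)z^{n-2}+O(|z|^{n-5/3}).
\end{equation}
Hence $\psi$ is a nonzero odd solution in $H^1(E)$ of order $n-2$. This contradicts the choice of $n$.

The eigenvalues of $Q$ on odd functions depend continuously on $X$ and never vanish. So the odd index is locally constant on $\cM$. It is zero at the gyroid by Lemma~\ref{lem:minimal}.
\end{proof}

\subsection{Estimates}

Let $\rho(z)$ be the smaller of $1/4$ and the distance from $z$ to the 2-division points, and let $\ell=\im\tau/2$. The letters $C$ and $c$ now denote positive universal constants.

\begin{lemma}\label{lem:estimates}
Every $X\in\cG$ satisfies
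\begin{equation}\label{eq:estimates}
	A+B\le\frac{C}{\rho^2},\qquad\qquad \int_{T\le y\le\ell-T}(A+B)\,dx\,dy\le\frac1T\quad(0<T<\ell/2).
\end{equation}
\end{lemma}

\begin{proof}
Let $U\subset E$ be an open set disjoint from $-U$. A function supported in $U$ has an odd extension, so $Q\ge0$ on such functions.

This applies to the disk of radius $\rho(z)$ about $z$. A logarithmic cutoff function then shows that $\int|\nabla N|^2\le2\pi/\log(1/\theta)$ on the concentric disk of radius $\theta\rho(z)$. For small fixed $\theta$, the $\varepsilon$-regularity theorem for harmonic maps~\cite{su} gives the first estimate.

It also applies to the annulus $0<y<\ell$. The test function $\min\{1,y/T,(\ell-y)/T\}$ gives the second estimate.
\end{proof}

We shall often use these bounds in the following way. Where $A+B$ is bounded, the functions $\log A$ and $\log B$ are bounded from above and have bounded Laplacian. By Harnack's inequality, a sequence of such functions on a connected domain has a subsequence that either converges or tends to $-\infty$, locally uniformly. For the same reason,
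\begin{equation}\label{eq:harnack}
	\max\, r^2A\le C\exp\big(c\mean\log(r^2A)\big)
\end{equation}
on every circle of radius $r\le1/8$ about a 2-division point. The same inequality, without the factors $r^2$, holds on the circles $y=\text{const}$ with $1\le y\le\ell-1$.

\section{Alexandrov embeddings}\label{sec:alexandrov}

\subsection{Collars and caps}

Let $X$ be a CMC gyroid, with shape operator $S$ and principal curvatures $\kappa_1\ge\kappa_2$. For $p\in M$, the \emph{cut distance} $\delta(p)$ is the largest length for which the normal segment at $p$ realizes the distance to $M$ in $W$. It is a continuous invariant function, and $0<\delta\le1/\kappa_1\le1/H$. The next lemma is a variant of the two-point computations of Andrews~\cite{andrews} and Brendle~\cite{brendle}. It is proved in the Appendix.

\begin{lemma}\label{lem:cut}
Suppose that $\delta(p)<1/\kappa_1(p)$, and let $\varepsilon>0$. Near $p$ there is a smooth function $\bar\delta\ge\delta$ with $\bar\delta(p)=\delta(p)$, and there is a unit vector $\nu=\nu_1e_1+\nu_2e_2+\nu_3N\ne N$, such that at $p$
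\begin{align}
	(1-\nu_3)\,\bar\delta_j&=(1-\delta\kappa_j)\nu_j,\label{eq:cut1}\\
	(1-\nu_3)\sum_j\frac{\bar\delta_{jj}}{(1-\delta\kappa_j)^2}&\le\varepsilon-\frac{2H}{1-\delta H}+\sum_j\frac{\kappa_j}{1-\delta\kappa_j}\Big(\nu_3-\frac{2\nu_j^2}{1-\nu_3}\Big)-\delta\sum_j\frac{\langle\nu,(\nabla_jS)e_j\rangle}{(1-\delta\kappa_j)^2}.\label{eq:cut2}
\end{align}
Here $e_1,e_2$ are principal directions, and $j=1,2$.
\end{lemma}

\begin{lemma}\label{lem:collar}
Every CMC gyroid satisfies $\delta\ge1/\max\kappa_1$. Every $X\in\cG$ is a CMC gyroid, and along a path in $\cG$ the extensions $F$ can be chosen continuously.
\end{lemma}

\begin{proof}
Suppose that $\min\delta<1/\max\kappa_1$, and apply Lemma~\ref{lem:cut} at a minimum point. Then $\bar\delta$ has a minimum there as well, so $\nu=-N$ by~\eqref{eq:cut1}. The left side of~\eqref{eq:cut2} is nonnegative. The right side is at most $\varepsilon-4H/(1-\delta H)$, by the convexity of $\kappa\mapsto\kappa/(1-\delta\kappa)$. For small $\varepsilon$ this is a contradiction.

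So $M$ has an embedded collar in $W$ whose width depends only on a curvature bound. Attach an abstract collar on the outside. Any sufficiently small invariant normal graph over $X$ is then the image of $M$ under an equivariant diffeomorphism supported in the two collars, so it extends to $W$ too. The permitted size of the graph is locally uniform on $\cM$. Hence the CMC gyroids form an open and closed subset of $\cM\cap\{H>0\}$, and extensions can be continued along paths. The members of $\cG$ near the gyroid belong to this subset.
\end{proof}

\begin{lemma}\label{lem:cap}
Let $X$ be a CMC gyroid, and let $x_3$ be any affine height function. Suppose that $X$ maps a compact disk in $M$ diffeomorphically onto $\partial K\cap\{x_3\ge0\}$, where $K$ is a convex body and this part of $\partial K$ has positive curvature. Then no tangent plane of $\partial K$ at a point with $x_3>0$ is vertical.
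\end{lemma}

\begin{proof}
This is Alexandrov's reflection argument~\cite{alexandrov}. Since $H>0$, the normal points into $K$. Let $K_t=K\cap\{x_3\ge t\}$. For $t$ near the top, $K_t$ lifts through $F$ to $W$ and meets $M$ only along the given disk. This remains true for all $t>0$. Indeed, at a first failure, $M$ would touch the flat face of $K_t$ from below, at an interior point where $N$ points upward. Then $x_3|_M$ would have a local maximum with Laplacian $2H>0$.

Suppose that a vertical tangent plane occurs, and let $t_*>0$ be the greatest height at which it does. For $t$ near the top, the mirror image of $K_t$ in the plane $x_3=t$ also lifts to $W$, and meets $M$ only along the rim. Decrease $t$ until either the reflected cap touches $M$ elsewhere, or $t=t_*$. By the interior maximum principle in the first case, and by Hopf's boundary lemma in the second, the reflected cap is contained in $M$. The two caps then form a compact component of $M$. But $M$ is connected and not compact.
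\end{proof}

\subsection{Round limits}

For the rest of this section and for Sections~\ref{sec:concentration}--\ref{sec:thin}, we consider a sequence $X_i\in\cG$, and pass to subsequences without further mention. We may assume that $\tau_i$ converges or that $\im\tau_i\to\infty$. A \emph{limit domain} is one of the following Riemann surfaces $\Sigma$, whose compact subsets are mapped into $E_i$ as indicated.
\begin{itemize}
	\item If $\tau_i\to\tau$, the \emph{core} is $\C/\langle1,\tau\rangle$ minus the 2-division points. It is mapped to $E_i$ by real linear maps tending to the identity.
	\item If $\im\tau_i\to\infty$, there are two cores, both equal to $(\C/\Z)\setminus\{0,1/2\}$. The \emph{first core} is mapped by the identity, and the \emph{second core} by $z\mapsto\tau_i/2+z$.
	\item For a 2-division point $p$ and numbers $\varepsilon_i\to0$, the plane $\C\setminus\{0\}$ is mapped by $z\mapsto p+\varepsilon_iz$.
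\end{itemize}

Pull back $A_i|dz|^2$ and $B_i|dz|^2$ to $\Sigma$. By~\eqref{eq:estimates} and Harnack's inequality, the densities converge locally smoothly to functions $A$ and $B$, each of which is either positive or identically zero. We call $\Sigma$ \emph{round} if $A>0$ and $B=0$, \emph{minimal} if $A=0$ and $B>0$, and \emph{flat} if $A=B=0$. In the first two cases, the surviving metric has curvature $1$.

We recall from~\cite[Proposition~4]{bryant} that a conformal metric of curvature $1$ and finite area on a punctured disk has a conical singularity. In suitable coordinates its developing map is $\zeta\mapsto\zeta^\alpha$, where $2\pi\alpha>0$ is the cone angle.

The maps from $\Sigma/\pm$ to $Y$ lift to maps from the universal cover $\hat\Sigma$ to $M$. The lifts are equivariant for homomorphisms
\[
	h_i\colon\pi_1(\Sigma/\pm)\to\Gamma .
\]
We may assume that the linear part $\bar h\colon\pi_1(\Sigma/\pm)\to O$ of $h_i$ is independent of $i$.

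\begin{lemma}\label{lem:flat}
No core is flat.
\end{lemma}

\begin{proof}
On a flat core, the Gauss maps converge to a constant vector, which is fixed by the image of $\bar h$. No axis of the cube carries rotations of both orders $2$ and $3$. This excludes the torus and the first core. On the second core, the two half-turns around the cone points would have equal linear parts, so their product would be trivial in $O$. But this product is the inverse of the product of the other two generators, which have orders $3$ and $2$.
\end{proof}

If $\Sigma$ is round, we rescale $\R^3$ so that $H_i=1$. After translations, the maps $X_i$ converge on $\hat\Sigma$ to a local isometry $X_\infty$ into the unit sphere. The following lemma says that $W$ fills this sphere.

\begin{lemma}\label{lem:round}
Let $\Sigma$ be round, and rescale as above.
\begin{enumerate}[label=(\alph*)]
	\item There are points $o_i\in W$ whose distance to $M$ tends to $1$, with $F_i(o_i)\to0$. For every compact $K\subset\hat\Sigma$ and all large $i$, each point of the image of $K$ in $M$ is the first point where a straight ray from $o_i$ meets $M$.
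	\item Two points of $\hat\Sigma$ with the same image under $X_\infty$ have the same image in $\Sigma/\pm$.
	\item For large $i$, the image of $h_i$ is finite, and $o_i$ can be chosen to be fixed by it.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard the cut distances $\delta_i$ as functions on $\Sigma$, and let
\[
	\delta_*(p)=\liminf_{i\to\infty,\ p'\to p}\delta_i(p')\in[0,1].
\]
Suppose that $f$ is smooth and that $\delta_*-f$ has a strict local minimum at a point $p$ with $\delta_*(p)<1$. Along a subsequence, $\delta_i-f$ has local minima at points $p_i\to p$ with $\delta_i(p_i)\to\delta_*(p)$. Near $p$ we have $\kappa_j\to1$ and $\nabla S\to0$, so Lemma~\ref{lem:cut} applies at $p_i$. Since
\[
	\frac{\nu_1^2+\nu_2^2}{1-\nu_3}=1+\nu_3\le2,
\]
the right side of~\eqref{eq:cut2} equals $\varepsilon-4/(1-\delta_*(p))+o(1)$. The function $\bar\delta-f$ also has a local minimum at $p_i$, and $0<1-\nu_3\le2$. In the limit we get
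\[
	\Delta f(p)\le-2(1-\delta_*(p))<0
\]
for the Laplacian of the round metric. If instead $\delta_*(p)=1$, then $f$ has a local maximum at $p$, so $\Delta f(p)\le0$. Thus $\delta_*$ is a bounded superharmonic function on the parabolic surface $\Sigma$. It is therefore constant, and the strict inequality shows that the constant is $1$. So $\delta_i\to1$ locally uniformly.

Let $K$ be compact and connected, and put $d_i=\min_K\delta_i$. For $p\in K$, let $o_i(p)\in W$ be the end of the normal segment of length $d_i$. The open ball of radius $d_i$ about $o_i(p)$ is an embedded Euclidean ball in $W$. The points $o_i(p)$ depend continuously on $p$, and $F_i(o_i(p))\to0$ uniformly. Hence they all lie within distance $o(1)$ of one of them, which we call $o_i$. The ray from $o_i$ toward $X_i(p)$ stays in the ball about $o_i$ until it is within $o(1)$ of the point $p$, and then meets $M$ transversally at that point. A diagonal argument over an exhaustion of $\hat\Sigma$ gives~(a).

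Now let $X_\infty(p)=X_\infty(p')$. As $X_\infty$ is a local diffeomorphism, there are $p_i'\to p'$ such that $X_i(p)$ and $X_i(p_i')$ lie in the same direction from $F_i(o_i)$. By~(a), $p$ and $p_i'$ have the same image in $M$, hence in $Y$. This proves~(b).

Apply the same argument to $p'=\gamma p$, where $\gamma\in\ker\bar h$. It shows that $h_i(\gamma)$ sends the image of a point close to $p$ to the image of $p$. A fixed neighborhood of $p$ injects into $Y$ and contains no cone point, so $h_i(\gamma)=1$ for large $i$. The group $\ker\bar h$ is finitely generated, and hence the image of $h_i$ is finite. Each of its elements sends $o_i(p)$ to a point $o_i(\gamma p)$, with $\gamma$ in a fixed finite set. So the orbit of $o_i$ has diameter $o(1)$, and we may replace $o_i$ by its barycenter.
\end{proof}

\section{Existence proof}\label{sec:proof}

\subsection{No concentration at the cone points}\label{sec:concentration}

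\begin{lemma}\label{lem:concentration}
Near each 2-division point $p$, the densities of $(A_i+B_i)|dz|^2$ with respect to $|dw|^2$ are uniformly bounded.
\end{lemma}

\begin{proof}
Suppose that their maxima $m_i$ over $|z-p|\le1/8$ tend to infinity, and rescale $w$ by $\sqrt{m_i}$. By~\eqref{eq:estimates}, the maximum points stay bounded. So the Gauss maps converge smoothly on the $w$-plane to a nonconstant map, and the corresponding limit domain $\C\setminus\{0\}$ is not flat. The constants $A_iB_i$ are bounded, so their rescalings tend to zero. The limit domain is therefore round or minimal.

Put $r=|z-p|=e^t$, and take means over circles:
\[
	a_i(t)=\tfrac12\mean\log(r^2A_i),\qquad b_i(t)=\tfrac12\mean\log(r^2B_i).
\]
Both functions are bounded from above, and~\eqref{eq:gauss} gives
\begin{equation}\label{eq:ode}
	a_i'+b_i'=2,\qquad a_i''=-b_i''=\mean\big(r^2(B_i-A_i)\big).
\end{equation}

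Assume first that the limit is round. Then $X_\infty$ is a conformal immersion of the whole $w$-plane into the sphere. In the limit, Jensen's inequality gives $a''\le-e^{2a}$, so $a'$ eventually becomes negative. By~\eqref{eq:harnack}, the area is finite. Thus $X_\infty$ is a rational function without critical points in $\C$, that is, a M\"obius transformation. For large $i$, the surface contains a convex cap that is close to almost the whole sphere. This contradicts Lemma~\ref{lem:cap}.

Assume next that the limit is minimal. Now it is $b'$ that eventually becomes negative. So there are $\lambda>0$ and $t_i\to-\infty$ such that $a_i(t_i)\to-\infty$, while $b_i'(t_i)$ is bounded and at most $-2\lambda$. For a large constant $k$, let $[t_i,t_i']$ be the maximal interval on which
\[
	t\le\log(1/8),\qquad a_i\le-k,\qquad b_i'\le-\lambda .
\]
On this interval $a_i'\ge2+\lambda$. By~\eqref{eq:ode} and~\eqref{eq:harnack}, $b_i'$ can increase there by at most $C\int e^{2ca_i}dt\le C'e^{-2ck}$. We choose $k$ so that this is less than $\lambda$. Then either $a_i(t_i')=-k$ or $t_i'=\log(1/8)$. Since $a_i''$ is bounded, $t_i'-t_i\to\infty$ in both cases, and hence $b_i(t_i')\to-\infty$.

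If $t_i'\to-\infty$, let $\Sigma$ be the limit domain with $\varepsilon_i=e^{t_i'}$. It is round because $a_i(t_i')=-k$. Otherwise let $\Sigma$ be the core that has $p$ as a puncture. It is round by Lemma~\ref{lem:flat}. In either case $a'\ge2+\lambda$ near the puncture $p$. So the area is finite there, and the cone angle on $\Sigma/\pm$ is $2\pi\alpha$ with $\alpha\ge1+\lambda/2$. The distinct points $\zeta$ and $e^{2\pi i/\alpha}\zeta$ of $\Sigma/\pm$ then have lifts with the same image in the sphere. This contradicts Lemma~\ref{lem:round}(b).
\end{proof}

It follows that the convergence on the cores extends smoothly across the 2-division points, in the coordinate $w$.

\subsection{Bounded tori}

\begin{proposition}\label{prop:thick}
If $\im\tau_i$ is bounded, then a subsequence of $X_i$ converges in $\cM$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:concentration} and~\eqref{eq:total}, the limit $B$ on the core is positive. Divide $X_i$ by $|q_i|$. The resulting metric is $|dz|^2/B_i$, and the mean curvature is $\sqrt{A_iB_i}$. So the metrics and the second fundamental forms of the rescaled closed surfaces $M/\Lambda$ converge smoothly. It remains to control the scale $|q_i|$.

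Suppose that $|q_i|\to\infty$. Choose a loop in the Laves graph modulo $\Lambda$ whose period is not zero. Its length in the rescaled manifold $W/\Lambda$ tends to zero. Constant vector fields of $\R^3$ pull back to $W/\Lambda$, so we can translate the loop, without changing its length, until it first meets the boundary. By Lemma~\ref{lem:collar}, it then lies in a collar of uniform width. It is therefore homotopic to a loop in $M/\Lambda$ whose length tends to zero. Such a loop is contractible for large $i$, which contradicts the choice of the period.

So $|q_i|$ is bounded. We choose the lifts so that the image of a base point stays bounded. Since $\Gamma$ is discrete, we may then assume that $h_i$ is independent of $i$. Its image is $\Gamma$. If $|q_i|\to0$, then $\Gamma$ would fix a point. Hence $|q_i|$ has a positive limit, and the immersions converge after equivariant reparameterization.
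\end{proof}

\subsection{Degenerating tori}\label{sec:thin}

\begin{proposition}\label{prop:thin}
If $\im\tau_i\to\infty$, then $H_i\to1/R_0$, and $X_i$ converges to the Laves packing in the sense of Theorem~\ref{thm:main}. The volume fractions tend to $\sqrt2\pi/24$.
\end{proposition}

\begin{proof}
It suffices to prove this for a subsequence. By~\eqref{eq:estimates}, the constants $A_iB_i$ tend to zero. So, by Lemma~\ref{lem:flat}, the first core is minimal or round.

\smallskip
\emph{The first core is not minimal.} Suppose it is. The metric $B|dz|^2$ has finite area by~\eqref{eq:estimates}. On the quotient of $\C/\Z$ by $\pm1$, it defines a metric of curvature $1$ on a sphere with three cone points, of angles $4\pi/3$, $\pi$ and $2\pi\alpha$. The number $\alpha$ is not an integer, for otherwise the monodromies around the first two points, of orders $3$ and $2$, would be inverse to each other. A conformal metric of curvature $1$ on the sphere with three cone points is determined by its angles when none of them is a multiple of $2\pi$~\cite{uy,eremenko}. Hence $B$ is invariant under $z\mapsto\bar z$.

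Put $u=-\frac12\log B$. Then $Lu_y=0$, and $u_y$ vanishes on $y=0$. By~\eqref{eq:singular},
\[
	u_y=-\frac{y}{3|z|^2}+O(y|z|^{-2/3}),
\]
which is negative near the origin for $y>0$. On the other hand, $u_y\to2\pi\alpha>0$ as $y\to\infty$. So $f=\max\{u_y,0\}$ is a bounded nonzero function on the half-cylinder $y>0$, vanishing on the boundary and near the origin.

As in the proof of Lemma~\ref{lem:estimates}, the limit form $Q$ is nonnegative on this half-cylinder. For cutoff functions $\chi_k(y)$ tending to $1$ with $\int|\nabla\chi_k|^2\to0$, we have
\[
	Q(\chi_kf)=\int f^2|\nabla\chi_k|^2\to0 .
\]
The Cauchy--Schwarz inequality for $Q$ then shows that $Lf=0$ on the half-cylinder. But $f$ vanishes on an open set, which contradicts unique continuation.

\smallskip
\emph{The surfaces are close to spheres about the vertices.} So the first core is round. Put $R_i=1/H_i$. The image of $h_i$ contains rotations of orders $2$ and $3$. By Lemma~\ref{lem:round}(c), the point $o_i$ is therefore a vertex of the Laves graph, and the image of $h_i$ is its stabilizer. Fill in the two cone points of $\Sigma/\pm$. The six-fold cover defined by $h_i$ is then a sphere with three punctures. By Lemma~\ref{lem:round}(a), it is mapped by $X_\infty$ injectively, hence onto the unit sphere minus three points. There is exactly one such piece around each vertex.

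We show that the rest of $Y$ is small. Let $a_i(y)$ be the mean of $\frac12\log A_i$ over the circle of height $y$, so that $a_i''=\mean(B_i-A_i)$. In the limit $a''\le-e^{2a}$. So there is $\lambda>0$ such that $a'(T)<-2\lambda$ for all large $T$. If also $T>1/\lambda$, then~\eqref{eq:estimates} gives $a_i'\le-\lambda$ on $[T,\ell_i-T]$ for large $i$. By~\eqref{eq:harnack}, $A_i$ decays exponentially along this annulus, uniformly in $i$. It also tends to zero on the second core, including its two cone points. The length element is $R_i\sqrt{A_i}\,|dz|$. Consequently the part $T\le y\le\ell_i$ of $Y$ has diameter at most $\varepsilon(T)R_i$ and area at most $\varepsilon(T)R_i^2$ for large $i$, where $\varepsilon(T)\to0$ as $T\to\infty$.

Thus $X_i(M)$ is within Hausdorff distance $o(R_i)$ of the spheres of radius $R_i$ about the vertices.

\smallskip
\emph{The radius tends to $R_0$.} Since $M$ is connected, two of these spheres must nearly meet. So $\liminf R_i\ge R_0$.

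Suppose that $R_i\ge(1+\theta)R_0$ for some $\theta\in(0,1)$. Each vertex is the center of a ball of radius $(1-o(1))R_i$ in $W$. We claim that there is a vertex $o_i'$ whose ball meets that of $o_i$ in $W$, and whose distance from $o_i$ lies between $R_i/4$ and $2R_i/(1+\theta)$. If $2R_0\ge R_i/4$, take a neighbor of $o_i$. Otherwise follow the graph from $o_i$ to the first vertex at distance at least $R_i/4$.

The map $F_i$ is injective on the union of two intersecting balls. So a cap of definite angular size on the boundary of the first ball lies inside the second, at a depth comparable to $R_i$. But by Lemma~\ref{lem:round}(a), the rays from $o_i$ meet $M$ at distance $(1+o(1))R_i$, in all directions away from the three punctures. This is a contradiction, and $R_i\to R_0$.

The three punctures are permuted transitively by the stabilizer, and the pieces can be joined to each other only there. So they are the points of contact. Finally, the volume of $W/\Lambda$ is at least that of the balls, which are disjoint after an arbitrarily small shrinking. It is at most $\operatorname{Area}(M/\Lambda)/3H_i$, by the Heintze--Karcher inequality, which follows from $\delta\le1/\kappa_1$; see~\cite{mr}. Both bounds tend to the volume of the packing. With eight spheres in a cubic cell, the fraction is $\frac{32}{3}\pi R_0^3=\sqrt2\pi/24$.
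\end{proof}

\subsection{The branch does not return}

We use the signed count of solutions developed by White~\cite{white} and by Rosenberg and Smith~\cite{rs}. Since we need it for invariant surfaces, we give the argument.

\begin{proposition}\label{prop:degree}
The function $\im\tau$ is unbounded on $\cG$.
\end{proposition}

\begin{proof}
Suppose not. By Proposition~\ref{prop:thick}, the closure $\cK$ of $\cG$ in $\cM$ is compact. By Lemma~\ref{lem:minimal}, it consists of $\cG$ and finitely many minimal surfaces, one of which is the gyroid, and it is open in $\cM\cap\{H\ge0\}$.

We first check that each $X\in\cG$ induces a generically injective map $Y\to\R^3/\Gamma$. If it did not, then by analyticity two disjoint open subsets of $Y$ would have the same image. Their normals would agree, because $H\neq0$. The resulting local isometry would preserve $q\,dz^2$. So $u(\pm z+z_0)=u(z)$ on an open set, for some $z_0\ne0$ in $E$. By analytic continuation, $u$ would have a second singular point, which is false.

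Hence, for every nonzero invariant Jacobi field $\varphi$ of $X$, there is a smooth $\Gamma$-invariant function $g$ on $\R^3$ with $\int_{M/\Lambda}\varphi\,(g\circ X)\ne0$. Since $\cK$ is compact, a finite-dimensional space of such functions suffices to make the equation
\[
	H_X=t+g\circ X
\]
regular in the unknowns $(X,t,g)$ near $\cK$. By Sard's theorem, we can fix an arbitrarily small $g$ for which the solutions $(X,t)$ near $\cK$ with $t\ge0$ form a compact regular 1-manifold. Its boundary lies in $t=0$, and has one point near each minimal surface in $\cK$. By Lemma~\ref{lem:minimal}, every boundary point is nondegenerate and has index one.

Consider an arc joining two boundary points. Adjoin to the linearized equation the $L^2$ product with the tangent vector of the arc. The resulting operator is invertible along the whole arc, so its Leray--Schauder sign is constant. Wherever $dt\ne0$, this sign is, up to a fixed factor, $(-1)^{\text{index}}\operatorname{sign}(dt)$. But $dt$ has opposite signs at the two ends, and both ends have index one. This is a contradiction.
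\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:values}]
The closure $\cK$ of $\cG$ is connected and locally path connected. The function $\im\tau$ is proper on it by Proposition~\ref{prop:thick}, and unbounded by Proposition~\ref{prop:degree}. For large integers $k$, the set $\cK\cap\{\im\tau>k\}$ contains no minimal surface. Only finitely many of its components reach the compact level set $\im\tau=k+1$. So we can choose nested components $U_k$ on which $\im\tau$ is unbounded, and points $X_k\in U_k$.

Join the gyroid to the first of these points through $\cG$, and join $X_k$ to $X_{k+1}$ within $U_k$. This gives a path $M_s$, $0\le s<1$, along which $\im\tau\to\infty$. Its members are Alexandrov embedded by Lemma~\ref{lem:collar}, and its limit is given by Proposition~\ref{prop:thin}. The corollary follows from the intermediate value theorem.
\end{proof}

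\section{Discussion}\label{sec:discuss}

\subsection{The other half of the family}

The inversion in a flat point of the gyroid normalizes $\Gamma$ and exchanges the labyrinths. Applied to Theorem~\ref{thm:main}, it continues the family to negative mean curvature. The complete family therefore joins two Laves packings of opposite handedness, with the gyroid in the middle.

\subsection{Other cone angles}

The proof of Proposition~\ref{prop:odd} uses little about $\Gamma$. For a CMC surface whose quotient is a sphere with cone points of orders $2,2,2,k$, where $k\ge3$, the coefficient $1/3$ in~\eqref{eq:singular} becomes $\beta=1-2/k$. The factor in~\eqref{eq:descent} becomes $n-1-\beta^2/(n-1)$, which again never vanishes. So the odd index is a deformation invariant for all these symmetry types.

\subsection{Embeddedness and uniqueness}

The surfaces $M_s$ are embedded for small $s$. The maximum principle prevents two sheets from meeting across $W$, but not from touching on the other side, and our estimates are too coarse to exclude this. We have also not shown that $\cG$ is a single curve. The computations in~\cite{gb97} support the following.

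\begin{conjecture}
The set $\cG$ is a real analytic arc, and all its members are embedded.
\end{conjecture}

\appendix

\section{Second derivatives of the cut distance}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Write $\delta=\delta(p)$, and let $o\in W$ be the end of the normal segment of length $\delta$ at $p$. It is a cut point, but not a focal point of this segment. So a second segment of length $\delta$ joins $o$ to $M$, at a point $p'$. Let $\nu\ne N$ be its direction at $o$, pointing away from $p'$. We develop neighborhoods of both segments into $\R^3$ by $F$.

The principal curvatures $\kappa_j'$ at $p'$ are at most $1/\delta$. Take a small piece of surface that touches $M$ at $p'$ from the outside, with principal curvatures slightly smaller than $\kappa_j'$. Let $d$ be the distance from this piece. Near $o$, the function $d$ is smooth and not smaller than the distance from $M$ in $W$. At $o$ we have $d=\delta$ and $\nabla d=\nu$. By the convexity of $\kappa\mapsto\kappa/(1-\delta\kappa)$, the piece can be chosen so that
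\begin{equation}\label{eq:lapd}
	\Delta d(o)\le\varepsilon-\frac{2H}{1-\delta H}.
\end{equation}

The derivative of $t\mapsto d(X+tN)-t$ at $t=\delta$ is $\nu_3-1<0$. So the equation
\begin{equation}\label{eq:implicit}
	d(Z)=\bar\delta,\qquad Z=X+\bar\delta N,
\end{equation}
defines a smooth function $\bar\delta$ near $p$ with $\bar\delta(p)=\delta$. A normal segment slightly longer than $\bar\delta$ is not minimizing. Hence $\bar\delta$ is an upper bound for the cut distance.

In normal coordinates at $p$ along the principal directions,
\begin{align*}
	Z_j&=(1-\delta\kappa_j)e_j+\bar\delta_jN,\\
	Z_{jj}&=\big(\bar\delta_{jj}+\kappa_j(1-\delta\kappa_j)\big)N-2\kappa_j\bar\delta_je_j-\delta(\nabla_jS)e_j .
\end{align*}
Differentiating~\eqref{eq:implicit} once gives~\eqref{eq:cut1}. Differentiating twice gives
\begin{equation}\label{eq:second}
	(1-\nu_3)\bar\delta_{jj}=\nabla^2d(Z_j,Z_j)+\kappa_j(1-\delta\kappa_j)\nu_3-2\kappa_j\bar\delta_j\nu_j-\delta\langle\nu,(\nabla_jS)e_j\rangle .
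\end{equation}

By~\eqref{eq:cut1}, the vectors $Z_j/(1-\delta\kappa_j)$ are orthogonal to $\nu-N$. So they are fixed by the reflection that exchanges $N$ and $\nu$. Their projections to $N^\perp$ are orthonormal, and therefore so are their projections to $\nu^\perp$. As $\nabla^2d$ annihilates $\nu$, we obtain
\[
	\sum_j\frac{\nabla^2d(Z_j,Z_j)}{(1-\delta\kappa_j)^2}=\Delta d(o).
\]
Divide~\eqref{eq:second} by $(1-\delta\kappa_j)^2$ and sum over $j$. Together with~\eqref{eq:cut1} and~\eqref{eq:lapd}, this gives~\eqref{eq:cut2}.
\end{proof}

\end{document}
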